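# The Gaudin Model in Complex Rank and Ideals of the Algebra of Matrices of Complex Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a global Langlands correspondence on the projective line between Deligne's interpolating categories and Feigin's algebra $U_t$ of matrices of complex size. For every $t\notin\mathbb Z$, the eigenlines of the Gaudin model for $\mathrm{GL}_t$, taken over all marked points and all simple objects, are in bijection with the isomorphism classes of stably free $U_t$-modules of rank one. The eigenlines for $\mathrm O_{t+1}$, and those for $\mathrm{Sp}_{t-1}$, correspond to the self-dual modules. The proof also gives a closed formula for every eigenvalue in terms of Calogero–Moser matrices.

## 1. Introduction

On the projective line, the center at the critical level acts through the higher Hamiltonians of the Gaudin model [FFR]. The Langlands correspondence then describes a spectrum: the joint eigenlines of these Hamiltonians are labeled by opers with trivial monodromy for the dual group [F, MTV1, Ry].

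The local input for this picture was recently extended to complex rank. Riesen [Ri] identified the critical-level center in Deligne's category $\mathrm{Rep}(\mathrm{GL}_t)$ with the classical $\mathcal W$-algebra of Feigin's Lie algebra $\mathfrak{gl}_{\lambda=t}$ [Fe, KM]. This Lie algebra comes from the associative algebra
$$U_t=U(\mathfrak{sl}_2)\big/\bigl(\Delta-\tfrac{t^2-1}{2}\bigr),$$
where $\Delta$ is the Casimir element. Riesen's proof matches two families of formulas, and $U_t$ enters only through a Poisson bracket on pseudodifferential operators. If $U_t$ is Langlands dual to $\mathrm{GL}_t$, then it should also supply the parameters for the global spectrum.

We show that it does, and that the parameters are its one-sided ideals. There are three steps.

1. We determine all Gaudin eigenvalues at non-integer rank by one formula.
2. We show that the same formula produces every stably free $U_t$-module of rank one.
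3. We deduce the correspondence in Types $A$, $B$ and $C$.

### The Gaudin side: eigenlines in interpolating categories

*Type $A$* refers to $\mathrm{Rep}(\mathrm{GL}_t)$, and *Type $B$* to $\mathrm{Rep}(\mathrm O_{t+1})$. A *marking* $X$ assigns a simple object $X_p$ to each $p\in\mathbb P^1$, with $X_p=\mathbf 1$ for almost all $p$. The Gaudin operators act on the finite-dimensional space
$$E(X)=\mathrm{Hom}\Bigl(\mathbf 1,\bigotimes_pX_p\Bigr).$$
A *Gaudin eigenline* is a marking together with a line in $E(X)$ preserved by these operators. Its eigenvalues are the coefficients of a pseudodifferential operator
$$L=\partial^t+\ell_1(x)\partial^{t-1}+\ell_2(x)\partial^{t-2}+\cdots,\qquad \ell_k\in\mathbb C(x),$$
which we call its *oper*.

### The dual side: modules over matrices of complex size

Let $D=\mathbb C(x)[\partial]$. As a substitute for the solution space of $L$, we use
$$M(L)=\{P\in D:\ P\,\partial^t=L\,Q\text{ for some }Q\in D\}.$$
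For $t\notin\mathbb Z$ one has $M(\partial^t)=U_t$, so $M(L)$ is a right $U_t$-module. It is the analogue of the $\mathrm{Mat}_N$-module $\mathrm{Hom}(\ker\partial^N,\ker L)$ attached to a differential operator of order $N$. In finite rank, that module is the same for all opers with trivial monodromy. In complex rank, it determines the oper.

The dual of a right $U_t$-module is made into a right module using the anti-involution equal to $-1$ on $\mathfrak{sl}_2$.

### Main theorem

**Theorem 1.1 (Global Correspondence in Complex Rank).** *Let $t\in\mathbb C\setminus\mathbb Z$.*

1. *The map $L\mapsto M(L)$ induces a bijection from the Gaudin eigenlines of $\mathrm{GL}_t$ onto the isomorphism classes of stably free right $U_t$-modules of rank one.*
2. *The same map induces a bijection from the Gaudin eigenlines of $\mathrm O_{t+1}$ onto the self-dual classes among these.*
3. *For the opers $L,\tilde L$ of two eigenlines,*
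$$\mathrm{Hom}_{U_t}(M(L),M(\tilde L))=\{P\in D: PL\in\tilde LD\}.$$

Thus an abstract $U_t$-module determines the marked points, the objects placed at them, and an eigenvector. Type $C$ is Corollary 8.1.

The bijection is explicit. By Theorem 4.4, when $\infty$ is unmarked the opers in Type $A$ are exactly
$$L=\partial^t+v\,(x-Z)^{-1}(W-Z)\,\partial^{t-1}(x-W)^{-1}u,\qquad W=Z+tY^{-1}.\tag{1.1}$$
Here $Z,Y$ are square matrices of any size, $Y$ is invertible, and $[Y,Z]+1=uv$ for a column $u$ and a row $v$.

### Relation to earlier work

The Gaudin model for $\mathrm{GL}_t$ was introduced by Feigin, Rybnikov and Uvarov [FRU]. They presented its Bethe algebra by interpolated no-monodromy equations, for a restricted class of objects and outside an unspecified finite set of ranks.

In finite rank, Mukhin, Tarasov and Varchenko [MTV2] identified the spectrum of the twisted Gaudin model on a weight space of $V^{\otimes N}$ with the Calogero–Moser space. Our use of Cherednik algebras follows their idea. In our setting the contractions between tensor factors create additional poles, which have to be removed.

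The wave operators below are Wilson's [W]. Their relation to ideals of the Weyl algebra comes from [CH, BW, BC]. Ideals of $U_t$ were classified in terms of quiver varieties by Baranovsky, Ginzburg and Kuznetsov [BGK]; see also [CEEF]. What is new here is the correspondence between these ideals and the Gaudin spectrum, together with formula (1.1). We do not treat integer $t$ or curves of higher genus.

### Organization of the paper

Sections 2–4 compute the Gaudin spectrum. Sections 5 and 6 study modules over $U_t$. Section 7 proves Theorem 1.1, and Section 8 gives applications.

# Part I. The Gaudin Model in Complex Rank

## 2. Categorical and Gaudin Background

We assume $t\notin\mathbb Z$ except when interpolating. A *classical value* of $t$ is a positive integer $N$, required to be even in Type $B$. The corresponding Lie algebra is $\mathfrak{gl}_N$ or $\mathfrak{so}_{N+1}$.

### 2.1. Opers of Complex Order

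Let $\Psi=\mathbb C(x)((\partial^{-1}))$ and $\theta=x\partial$. A prime always denotes the automorphism $a'=\partial^ta\partial^{-t}$ of $\Psi$, so that
$$\partial'=\partial,\qquad x'=x+t\partial^{-1},\qquad \theta'=\theta+t.$$
For $k\in\mathbb Z$, put $[\theta]_k=x^k\partial^k$. This is a rational function of $\theta$ of degree $k$, with integer zeros and poles.

An *oper* is an expression $L=g\partial^t$, with $g\in\Psi$ monic of order zero. Regard $D$ as the algebra of rational differential operators on densities of weight $(1+t)/2$. Then $\mathrm{PGL}_2$ acts on $D$ and on $\Psi$, and we set $\gamma L=\gamma(g)\partial^t$. At integer $t$, this is the usual action on operators from weight $(1-t)/2$ to weight $(1+t)/2$.

Let $\dagger$ be the anti-involution $x\mapsto x$, $\partial\mapsto-\partial$. Put $a^*=(a^\dagger)'$ and $L^*=g^*\partial^t$.

### 2.2. Interpolating Categories

We recall some facts from [D, E]. Both categories are semisimple and generated by a standard object $V$.

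In Type $A$, the simple objects $X_{\lambda,\mu}$ are labeled by pairs of partitions. The object $X_{\lambda,\mu}$ occurs in $V^{\otimes|\lambda|}\otimes V^{*\otimes|\mu|}$ and in no shorter tensor word. Its multiplicity space there is an irreducible representation of $S_{|\lambda|}\times S_{|\mu|}$.

In Type $B$, the same holds for $X_\lambda\subset V^{\otimes|\lambda|}$ and the group $S_{|\lambda|}$. In this type we put $\mu=\lambda$.

### 2.3. The Gaudin Operators

Place objects $X_1,\dots,X_n$ at points $z_1,\dots,z_n\in\mathbb C$. By [Ri], the coefficients of the universal oper are Segal–Sugawara vectors. Evaluating them at the $z_a$ gives endomorphisms $\hat\ell_k(x)$ of $\bigotimes X_a$; for Type $A$, see also [FRU].

Each $\hat\ell_k(x)$ is homogeneous of degree $k$ in the functions $(x-z_a)^{-1}$. Its coefficients are $\mathbb C[t]$-linear combinations of diagrams built from the Lie algebra actions. An object placed at $\infty$ does not enter the formula.

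At a classical value, $\partial^N+\sum\hat\ell_k\partial^{N-k}$ is the usual universal differential operator. In Type $A$ it is $\mathrm{cdet}\bigl(\partial-\sum_aE^{(a)}/(x-z_a)\bigr)$. In Type $B$ it is the scalar form of an $\mathfrak{sp}_N$-oper.

We use the following properties. In (G2)–(G4), the points are distinct.

**(G1)** The operators $\hat\ell_k(x_0)$, for $x_0\notin\{z_a\}$, commute. They are natural in the $X_a$ and symmetric in the pairs $(X_a,z_a)$. Two objects at the same point may be replaced by their tensor product.

**(G2)** They commute with the commuting operators $H_a=\sum_{b\ne a}\Omega_{ab}/(z_a-z_b)$, where $\Omega$ is the Casimir tensor.

**(G3)** If $X_a$ is simple with label $(\lambda,\mu)$, then the terms $(x-z_a)^{-k}\partial^{t-k}$ of $\partial^t+\sum\hat\ell_k\partial^{t-k}$ sum to $\partial^t\chi((x-z_a)\partial)$, where
$$\chi(s)=\prod_{i\ge1}\frac{s-t+i-\lambda_i}{s-t+i}\ \prod_{j\ge1}\frac{s-j+1+\mu_j}{s-j+1}.$$

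**(G4)** On invariants, $\partial^t+\sum\hat\ell_k\partial^{t-k}$ is $\mathrm{PGL}_2$-equivariant as a function of the points in $\mathbb P^1$.

These are standard at classical values [FFR, F, MTV1], where (G3) is the formula for the exponents. They hold at $t$ by interpolation. Indeed, diagrams are linearly independent for large $N$, and the projectors onto simple objects are rational in $t$ with only integer poles.

Since $t\notin\mathbb Z$, the function $\chi$ determines $(\lambda,\mu)$. Hence the oper of an eigenline determines its marking.

We also need the following theorem in finite rank [F, MTV1].

**(G5)** At a classical value $N$, place irreducible representations at distinct finite points, and let $L$ be an eigenvalue on the invariants. Then $L$ is a Fuchsian differential operator, self-adjoint in Type $B$. Its kernel has a basis of rational functions of degrees $0,1,\dots,N-1$ at infinity.

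### 2.4. Tensor Products of Standard Objects

Fix $r\ge0$. We use the following notation throughout Part I.

* In Type $A$, let $n=2r$ and $\Gamma=S_r\times S_r$. For $a\le r$, let $X_a=V$ and $\epsilon_a=1$. For $a>r$, let $X_a=V^*$ and $\epsilon_a=-1$.
* In Type $B$, let $n=r$, $\Gamma=S_r$ and $X_a=V$.

Put $E_r=\mathrm{Hom}(\mathbf 1,\bigotimes X_a)$. Write $a\sim b$ if $a\ne b$ lie in the same $\Gamma$-orbit. Then $\Omega_{ab}=\mathsf P_{ab}-\mathsf Q_{ab}$, where $\mathsf P$ is the flip and $\mathsf Q$ is evaluation followed by coevaluation. In Type $A$, we set $\mathsf P_{ab}=0$ for $a\not\sim b$, and $\mathsf Q_{ab}=0$ for $a\sim b$.

At distinct points, the first two Gaudin operators satisfy
$$\hat\ell_1=-\sum_a\frac{\epsilon_a}{x-z_a},\qquad \operatorname{Res}_{z_a}\hat\ell_2=-H_a+\sum_{b\neq a}\frac{\epsilon_a\epsilon_b}{z_a-z_b}\qquad\text{(Type }A),\tag{2.1}$$
$$\hat\ell_1=0,\qquad \operatorname{Res}_{z_a}\hat\ell_2=-2H_a\qquad\text{(Type }B).\tag{2.2}$$

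**Lemma 2.1.** *For generic $z$, the $H_a$ have simple joint spectrum on $E_r$. There is a nondegenerate bilinear form on $E_r$ for which all $\hat\ell_k(x_0)$ are symmetric, for every $z\in\mathbb C^n$.*

*Proof.* Take $z_a=\varepsilon^{-a}$ and let $\varepsilon\to0$. Then $z_aH_a$ tends to the Jucys–Murphy element $\sum_{b<a}\Omega_{ab}$. These elements are diagonal in the branching basis of $E_r$. The basis is labeled by sequences of partitions from $\emptyset$ to $\emptyset$ in which each step adds or removes a box. In Type $A$, all additions come first.

The Casimir acts on the object labeled by $\lambda$ (with $\mu=\emptyset$ in Type $A$) as $t|\lambda|+2\sum c$, where $c$ runs over the contents of the boxes. So adding a box of content $c$ gives the eigenvalue $c$, and removing it gives $-t-c$. As $t\notin\mathbb Z$, the eigenvalues determine the sequence. This proves the first claim.

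The pairing obtained by gluing diagrams is nondegenerate, by semisimplicity. The operators $\mathsf P_{ab}$ and $\mathsf Q_{ab}$ are symmetric for it. For generic $z$, each $\hat\ell_k(x_0)$ is a polynomial in the $H_a$, and hence is symmetric. The second claim follows by continuity. ∎

## 3. Calogero–Moser Opers

### 3.1. Calogero–Moser Spaces

Let $\mathcal C_r$ be the variety of quadruples $\xi=(Z,Y,u,v)$ satisfying
$$[Y,Z]+1=uv,$$
modulo $\mathrm{GL}_r$. Here $Z,Y$ are $r\times r$ matrices, $u$ is a column and $v$ is a row. By [W], $\mathcal C_r$ is a smooth, irreducible, affine symplectic variety of dimension $2r$. The locus where $Y$ has a single prescribed eigenvalue has dimension $r$.

If $Z$ has distinct eigenvalues, then $\xi$ has the standard form $\xi(z,p)$:
$$Z=\mathrm{diag}(z_a),\qquad Y_{aa}=p_a,\qquad Y_{ab}=(z_b-z_a)^{-1},\qquad u_a=v_a=1.$$

Let $\mathcal C_r^\times$ be the open set where $Y$ is invertible. Define
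$$\tau\xi=(Z^T,-Y^T,v^T,u^T),\qquad \iota_s\xi=(Z+sY^{-1},Y,u,v)\quad(\xi\in\mathcal C_r^\times).$$
The involution $\tau$ is anti-symplectic. We have $\tau\iota_s=\iota_{-s}\tau$ and $\tau\xi(z,p)=\xi(z,-p)$.

Put $\alpha=x-Z$ and $\beta=\partial-Y$, so that $\beta\alpha-\alpha\beta=uv$. Wilson's wave operator and its inverse are
$$K_\xi=1-v\alpha^{-1}\beta^{-1}u,\qquad K_\xi^{-1}=1+v\beta^{-1}\alpha^{-1}u.\tag{3.1}$$
In particular, $K_\xi^\dagger=K_{\tau\xi}^{-1}$.

### 3.2. The Oper of a Calogero–Moser Point

**Definition 3.1.** For $\xi\in\mathcal C_r^\times$ and any $t\in\mathbb C$, let $L_\xi=K_\xi\,\partial^t\,K_{\iota_t\xi}^{-1}$.

**Lemma 3.2.** *The oper $L_\xi$ is given by (1.1), and $L_\xi^*=L_{\tau\iota_t\xi}$.*

*Proof.* Put $\tilde\alpha=(x-W)'$. Then
$$\tilde\alpha=\alpha-t\beta\,\partial^{-1}Y^{-1}.\tag{3.2}$$
Multiply out and substitute $uv=\beta\alpha-\alpha\beta$. This gives
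$$L_\xi\partial^{-t}=(1-v\alpha^{-1}\beta^{-1}u)(1+v\beta^{-1}\tilde\alpha^{-1}u)=1+v\alpha^{-1}\beta^{-1}(\alpha-\tilde\alpha)\tilde\alpha^{-1}u.$$
By (3.2), this is (1.1). The second claim follows from $K_\xi^\dagger=K_{\tau\xi}^{-1}$ and $\iota_t\tau\iota_t=\tau$. ∎

Write $\ell_k(x;\xi)$ for the coefficients of $L_\xi$.

**Lemma 3.3.** *The functions $\ell_k(x;\xi)$, together with the coefficients of $\det(x-Z)$, separate points and tangent vectors of $\mathcal C_r^\times$.*

*Proof.* Put $C=W-Z=tY^{-1}$ and $\rho(x,y)=v(x-Z)^{-1}C(y-W)^{-1}u$. By (1.1),
$$\ell_{k+1}(x;\xi)=\binom{t-1}{k}\,\partial_y^k\rho(x,y)\big|_{y=x}.$$
The binomial coefficients are nonzero, so these functions determine $\rho$. The same holds for first-order variations. Hence our data determine the functions $vZ^iCW^ju$ and $vZ^du=\operatorname{tr}Z^d$. Let $\mathcal A$ be the algebra that these functions generate.

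We show, by induction on $d$, that $vwu\in\mathcal A$ for every word $w$ of length $d$ in $Z,C$. We have
$$t[Z,C]+C^2=CuvC.$$
Inserting the right-hand side into a word gives a product of two shorter expressions of the same kind. We may therefore compute in $\mathbb C\langle Z,C\rangle/(t[Z,C]+C^2)$, whose part of degree $d$ has dimension at most $d+1$.

Since $Z^iCW^j=Z^iW^{j+1}-Z^{i+1}W^j$, it suffices to show that the elements $Z^iW^{d-i}$ are linearly independent in this algebra. The homomorphism $Z\mapsto x$, $C\mapsto-t\partial^{-1}$ sends them to
$$[\theta]_i\,[\theta-t-i]_{d-i}\,\partial^{-d},\qquad 0\le i\le d.$$
Evaluating these polynomials at $\theta=0,\dots,d$ gives a triangular matrix with nonzero diagonal entries $i!\,[-t]_{d-i}$. This completes the induction.

The vectors $wu$ span $\mathbb C^r$. Otherwise $[Y,Z]=-1$ on a nonzero quotient, which is impossible. Similarly, the rows $vw$ span the dual space. Near any given point, choose bases $w_ju$ and $v\tilde w_i$. In the basis $w_ju$, the entries of $Z,C,u,v$ lie in $\mathcal A$ localized at $\det(v\tilde w_iw_ju)$. The lemma follows. ∎

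### 3.3. The Spectral Variety

For any $t\in\mathbb C$, define $\Lambda_r(t)\subset\mathcal X_r$ as follows.

* In Type $A$, let $\mathcal X_r=\mathcal C_r\times\mathcal C_r$. Let $\Lambda_r(t)=\mathcal C_r^\times$, embedded by $\xi\mapsto(\xi,\iota_t\xi)$.
* In Type $B$, let $\mathcal X_r=\mathcal C_r$ and $\Lambda_r(t)=\{\xi\in\mathcal C_r^\times:\iota_t\xi=\tau\xi\}$.

The next lemma prevents exceptional non-integer ranks from appearing when we interpolate.

**Lemma 3.4.** *If $\xi\in\mathcal C_r$ and $t\notin\mathbb Z$, then $\det\bigl((x-Z)Y-t\bigr)$ is a nonzero polynomial in $x$.*

*Proof.* Put $\Pi=(x-Z)Y-t$, and suppose that $\det\Pi=0$. Choose a nonzero polynomial column $c$ with $\Pi c=0$, and a nonzero polynomial row $b$ with $b\Pi=0$, both of minimal degree. Their leading coefficients are killed by $Y$.

Let a dot denote $d/dx$. From $[Y,\Pi]=(1-uv)Y$ and $\dot\Pi=Y$, we obtain
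$$\Pi(Yc-\dot c)=u\,(vYc),\qquad (bY+\dot b)\Pi=-(bu)\,vY.$$
Multiplying the first identity by $b$ gives $(bu)(vYc)=0$.

If $vYc=0$, then minimality forces $Yc=\dot c$. Thus $(x-Z)\dot c=tc$, and so $t=\deg c$.

If $bu=0$, then minimality forces $bY=-\dot b$. Thus $tb=b(x-Z)Y=-\dot b(x-Z)-b$, and so $t=-\deg b-1$.

Both cases contradict $t\notin\mathbb Z$. ∎

**Proposition 3.5.** *Let $\overline\Lambda$ be the Zariski closure of $\bigcup_s\{s\}\times\Lambda_r(s)$ in $\mathbb C\times\mathcal X_r$. For $t\notin\mathbb Z$, its fiber over $t$ is $\Lambda_r(t)$ as a set. In particular, $\Lambda_r(t)$ is closed.*

*The variety $\Lambda_r(t)$ is smooth and irreducible of dimension $n$, except in Type $B$ with $r$ odd, when it is empty.*

*Proof.* The union is closed in the open set $\det Y\ne0$. On $\overline\Lambda$ we have
$$\det\bigl((x-Z)Y-s\bigr)=\det Y\cdot\det(x-W).\tag{3.3}$$
Here $W$ denotes the first matrix of the second point in Type $A$, and $Z^T$ in Type $B$. By Lemma 3.4, $\det Y$ does not vanish on the fiber over $t$. This proves the first claim.

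The second claim is clear in Type $A$. In Type $B$, the map $\iota_{t/2}$ identifies $\Lambda_r(t)$ with the fixed locus of $\tau$ on $\mathcal C_r^\times$. Since $\tau$ is anti-symplectic, this locus is smooth of pure dimension $r$. On it, $Y$ has distinct eigenvalues $\pm y_1,\dots,\pm y_k$, where $\pm y_i$ has multiplicity $m_i$ and $\sum m_i=r/2$.

Decompose $\mathbb C^r$ into generalized eigenspaces of $Y$. The diagonal blocks of a quadruple are arbitrary Calogero–Moser quadruples with one $Y$-eigenvalue. The equation $[Y,Z]+1=uv$ then determines the other blocks of $Z$ uniquely.

A point is fixed by $\tau$ exactly when its block at $-y_i$ is the image under $\tau$ of its block at $y_i$. So the stratum with given multiplicities has dimension $k+r/2$. Only the stratum with all $m_i=1$ has dimension $r$. That stratum is irreducible, being the image of an open subset of $\mathcal C_1^{r/2}$. ∎

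## 4. The Spectrum of the Gaudin Model

We first compute the eigenvalues for standard objects at distinct points. We then let the points collide, which produces all simple objects.

Given distinct $z_a$ and numbers $h_a$, define two points $\xi_\pm\in\mathcal C_r$ in standard form. The point $\xi_+$ is built from the pairs $(z_a,h_a)$ with $a\le r$. The point $\xi_-$ is built from the pairs $(z_a,-h_a)$, with $a>r$ in Type $A$ and with all $a$ in Type $B$.

Call $z_a$ *positive* if it enters $\xi_+$, and *negative* if it enters $\xi_-$. In Type $B$ every point is both. Let $\Xi(z,h)\in\mathcal X_r$ be $(\xi_+,\xi_-)$ in Type $A$, and $\xi_+$ in Type $B$.

### 4.1. The Finite-Rank Computation

At a point $z$, put
$$\mathcal O=\mathbb C[[x-z]],\qquad \mathcal S_p=\mathbb C\bigl((x-z)^{-1}+p\bigr)+(x-z)\mathcal O.$$
Under the residue pairing, $\mathcal O^\perp=\mathcal O$ and $\mathcal S_p^\perp=\mathcal S_{-p}$.

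For $\xi=\xi(z,p)$, expanding at each $z_a$ shows that
$$e^{x\zeta}\Bigl(c_0+\sum_a\frac{c_a}{x-z_a}\Bigr)\in\mathcal S_{p_a}\text{ at every }z_a\iff(\zeta-Y)c=-c_0u.\tag{4.1}$$
For generic $\zeta$, the unique solution with $c_0=1$ is $\psi_\xi=K_\xi e^{x\zeta}$.

**Lemma 4.1.** *Let $t=N\ge\max(r,4)$ be classical, and let the $z_a$ be distinct. Suppose an eigenvector in the finite-rank invariants has oper $L$ and $H_a$-eigenvalues $h_a$. Then $\Xi(z,h)\in\Lambda_r(N)$ and $L=L_{\xi_+}$.*

*Proof.* **Step 1: local subspaces.** Translate $z_a$ to $0$. By (G3), the exponents of $L$ there are:

* $0,\dots,N-2,N$ at a positive point in Type $A$;
* $-1,1,\dots,N-1$ at a negative point in Type $A$;
* $-1,1,\dots,N-2,N$ in Type $B$.

Put $\mathcal S(L)=\ker L+x^{N-1}\mathcal O$. By (G5), it has the form $\mathcal S_p$ at a negative point, and equals $\mathcal O$ otherwise. The exponents of $L^\dagger$ are obtained by $s\mapsto N-1-s$. So $\mathcal S(L^\dagger)$ has the form $\mathcal S_p$ at a positive point, and equals $\mathcal O$ otherwise.

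The residue of $\varphi\,L\psi$ vanishes if $\psi\in\ker L$, if $\varphi\in\ker L^\dagger$, or if both lie in $x^{N-1}\mathcal O$. Hence
$$L\,\mathcal S(L)\subset\mathcal S(L^\dagger)^\perp.$$

**Step 2: their parameters.** We claim that $\mathcal S(L)=\mathcal S_{-h_a}$ at negative points, and that $\mathcal S(L^\dagger)^\perp=\mathcal S_{h_a}$ at positive points. Let $a_0$ be the constant term of $\ell_1$, and let $b=\operatorname{Res}\ell_2$.

At a positive point in Type $A$, Step 1 shows that all $\ell_k$ have at most simple poles. Therefore
$$Lx^{N-1}/(N-1)!=-x^{-1}+a_0+b+O(x).$$
By (2.1), $-a_0-b=h_a$, as required.

At a negative point, write $Lx^s=I_0(s)x^{s-N}+I_1(s)x^{s-N+1}+\cdots$. The polynomial $I_0$ is monic, with the exponents as roots, and
$$I_1=a_0[s]_{N-1}+b[s]_{N-2}+\text{lower terms}.$$
There are no logarithmic solutions, so $I_1(s)=0$ whenever $s$ and $s+1$ are both exponents. The parameter of $\mathcal S(L)$ is $p=-I_1(-1)/I_0(0)$.

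In Type $A$, we obtain $I_1=(a_0s+b)\prod_{j=1}^{N-2}(s-j)$. Hence $p=b-a_0=-h_a$.

In Type $B$, we have $a_0=0$, and self-adjointness gives $I_1(s)=I_1(N-2-s)$. Thus
$$I_1=b\bigl(s-\tfrac{N-2}{2}\bigr)\prod_{j=1}^{N-3}(s-j).$$
Hence $p=b/2=-h_a$, by (2.2). Since $L^\dagger=L$, the claim follows in this case too.

**Step 3: the global identity.** By (4.1), $\psi_{\xi_-}$ lies in $\mathcal S(L)$ at every marked point. So $L\psi_{\xi_-}$ has poles only at positive points, and lies in $\mathcal S_{h_a}$ there. Also $e^{-x\zeta}L\psi_{\xi_-}\to\zeta^N$ as $x\to\infty$. Applying (4.1) again,
$$L\psi_{\xi_-}=\zeta^N\psi_{\xi_+}.\tag{4.2}$$

Let $\mathcal V$ be the space of rational functions that lie in $\mathcal S_{-h_a}$ at the negative points and have no other finite poles. It contains $\ker L$.

Suppose $\psi\in\mathcal V$ vanishes at infinity. Then $L\psi$ has at most $r$ poles, all simple, and is $O(x^{-N-1})$. So $L\psi=0$, and (G5) gives $\psi=0$. This has two consequences. By (4.1), $\xi_-\in\mathcal C_r^\times$. By counting dimensions, $\ker L$ consists of all elements of $\mathcal V$ of degree less than $N$.

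It follows that the first $N$ Taylor coefficients of $\psi_{\xi_-}$ at $\zeta=0$ form a basis of $\ker L$. Put $\xi=\iota_{-N}\xi_-$. By (1.1), $L_\xi$ is a monic differential operator of order $N$. It kills this basis, because $L_\xi\psi_{\xi_-}=\zeta^N\psi_\xi$ and $\psi_\xi$ is regular at $\zeta=0$. Thus $L=L_\xi$.

Now (4.2) gives $\psi_\xi=\psi_{\xi_+}$. Comparing the $r$ poles in $x$ and using (4.1), we conclude that $\xi=\xi_+$. ∎

### 4.2. Interpolation

**Proposition 4.2.** *Let $t\notin\mathbb Z$, and let $z$ be generic. For every eigenline in $E_r$, we have $\Xi(z,h)\in\Lambda_r(t)$ and $L=L_{\xi_+}$.*

*Proof.* Let $T$ be the Zariski open set of pairs $(s,z)$ for which the $z_a$ are distinct and the $H_a$, with parameter $s$, have simple joint spectrum. By Lemma 2.1, it meets the hyperplane $s=t$.

The eigenlines form a finite étale cover $\Sigma\to T$. This map is open, so the points at which $s$ is a large classical value are Zariski dense in $\Sigma$. By Lemma 4.1, $(s,\Xi(z,h))\in\overline\Lambda$ on all of $\Sigma$, and $L=L_{\xi_+}$ wherever $\det Y\neq0$. Now apply Proposition 3.5. ∎

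### 4.3. Cherednik Algebras

Let $s_{ab}\in\Gamma$ denote the transpositions. The rational Cherednik algebra $\mathbf H$ is the subalgebra of $\mathbb C(z)[h_1,\dots,h_n]\rtimes\Gamma$ generated by $\mathbb C[z]$, $\Gamma$ and the elements
$$y_a=h_a-\sum_{b\sim a}(z_a-z_b)^{-1}s_{ab}.$$
Let $e\in\mathbb C\Gamma$ be the symmetrizer. We use two results of Etingof and Ginzburg [EG].

* Pullback along $(z,h)\mapsto\Xi(z,h)$ identifies $\mathbb C[\mathcal X_r]$ with the center $\mathbf Z$ of $\mathbf H$.
* One has $\mathbf Z\cong e\mathbf He$, and $\mathbf He$ gives a Morita equivalence between $\mathbf H$ and $\mathbf Z$.

In particular, $\mathcal P_\xi=\mathbf He\otimes_{\mathbf Z}\mathbb C_\xi$ is a simple module for each $\xi\in\mathcal X_r$. The next lemma is essentially due to Bellamy [Be2].

**Lemma 4.3.** *Let $z^\circ\in\mathbb C^n$ have maximal ideal $\mathfrak m\subset\mathbb C[z]$ and stabilizer $\Gamma^\circ$. Then $\mathcal P_\xi/\mathfrak m\mathcal P_\xi$ is a multiplicity-free representation of $\Gamma^\circ$.*

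*Proof.* By the Bezrukavnikov–Etingof isomorphism [BE, Be1], the generalized $z^\circ$-eigenspace of $\mathcal P_\xi$ is either zero or a simple module over the Cherednik algebra of $\Gamma^\circ$. The group $\Gamma^\circ$ is again a product of symmetric groups. So we may assume that $z^\circ=0$ and $\Gamma^\circ=\Gamma$.

For an irreducible representation $S$, form the right module $\Delta_S=S^*\otimes_{\mathbb C[z]\rtimes\Gamma}\mathbf H$. The multiplicity of $S$ is the dimension of
$$\Delta_S\otimes_{\mathbf H}\mathcal P_\xi=\Delta_Se\otimes_{\mathbf Z}\mathbb C_\xi.$$
Grade $\mathbf H$ by $\deg y_a=1$ and $\deg z_a=-1$. Every proper graded submodule of $\Delta_S=S^*\otimes\mathbb C[y]$ lies in positive degrees, so there is a largest one. By Morita equivalence, the same is true of $\Delta_Se$. Hence $\Delta_Se$ is a cyclic $\mathbf Z$-module. ∎

### 4.4. Arbitrary Markings

Call a marking *finite* if $X_\infty=\mathbf 1$.

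**Theorem 4.4 (The Gaudin Spectrum).** *Let $t\notin\mathbb Z$, in Type $A$ or $B$.*

1. *The opers of eigenlines with finite markings are exactly the $L_\xi$ with $\xi\in\Lambda_r(t)$ and $r\ge0$.*
2. *For a finite marking with labels $(\lambda_p,\mu_p)$, each eigenvalue comes from a point $\xi$ satisfying*
$$\det(x-Z)=\prod_p(x-p)^{|\lambda_p|},\qquad\det(x-W)=\prod_p(x-p)^{|\mu_p|}.$$
3. *For every marking, $E(X)$ is a cyclic module over the Gaudin operators, and each joint eigenspace is a line.*

*Proof.* By (G4), it suffices to treat finite markings. Let $L$ be an eigenvalue on $E(X)$, and let $E(X)_L$ be its generalized eigenspace. Put $r=\sum|\lambda_p|$. Since $E(X)\ne0$, we also have $r=\sum|\mu_p|$.

Choose $z^\circ\in\mathbb C^n$ so that the standard objects placed at each $p$ form the shortest word containing $X_p$. By (G1) and (G3), the generalized $L$-eigenspace of $E_r$ at $z^\circ$ is
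$$(E_r)_L=E(X)_L\otimes S,\tag{4.3}$$
where $S$ is an irreducible representation of $\Gamma^\circ$. If $z_a^\circ=z_b^\circ$, then $\mathsf Q_{ab}$ kills this space, because it factors through a shorter word at that point.

**Step 1: a Cherednik module.** Let $R$ be the completion of $\mathbb C[z]^\Gamma$ at the image of $z^\circ$. Put
$$\mathcal N=R\otimes_{\mathbb C[z]^\Gamma}\mathbb C[z]\otimes E_r,$$
with the diagonal action of $\Gamma$. It is a free $R$-module of finite rank.

The operators $\hat\ell_k(x_0)$, for $x_0\notin\{z^\circ_a\}$, generate a finite commutative $R$-algebra that commutes with $\mathbb C[z]\rtimes\Gamma$. As $R$ is complete, $L$ cuts out a direct summand $\mathcal N_L$, and $\mathcal N_L/\mathfrak m\mathcal N_L=(E_r)_L$.

We claim that
$$\mathsf Q_{ab}\,\mathcal N_L\subset(z_a-z_b)\,\mathcal N.\tag{4.4}$$
Modulo $z_a-z_b$, the operator $\mathsf Q_{ab}$ commutes with the Gaudin operators, by (G1). So the idempotent $\mathsf Q_{ab}/\dim V$ acts on $\mathcal N_L/(z_a-z_b)\mathcal N_L$. It vanishes on the fiber at every point of $\Gamma z^\circ$ with $z_a=z_b$. Its image is a direct summand, and is therefore zero by Nakayama's lemma. This proves (4.4).

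Invert all differences $z_a-z_b$, and let $h_a$ act as $H_a$. By (G2), this makes the localization of $\mathcal N_L$ an $\mathbf H$-module. If $\sigma_{ab}$ exchanges the variables $z_a$ and $z_b$, then
$$y_a=\sum_{b\sim a}\frac{1}{z_a-z_b}\,\mathsf P_{ab}(1-\sigma_{ab})-\sum_{b\ne a}\frac{\mathsf Q_{ab}}{z_a-z_b}.$$
The first sum consists of divided differences and preserves $\mathcal N$. The second maps $\mathcal N_L$ into $\mathcal N$, by (4.4). Since $\mathcal N_L$ is a direct summand, it is itself an $\mathbf H$-module. Therefore
$$\mathcal N_L\cong\mathbf He\otimes_{\mathbf Z}e\mathcal N_L.\tag{4.5}$$

**Step 2: its support.** By Lemma 2.1 and Proposition 4.2, two operator identities hold for generic $z$. Functions vanishing on $\Lambda_r(t)$ act by zero, and the function $\ell_k(x_0;\cdot)$ acts as $\hat\ell_k(x_0)$. Hence both hold on the torsion-free module $\mathcal N_L$. The denominators of $\ell_k(x_0;\cdot)$ cause no difficulty, since they are units in $R$.

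The image of $R\otimes\mathbb C[\Lambda_r(t)]$ in $\mathrm{End}(\mathcal N_L)$ is a nonzero finite $R$-algebra. Each of its maximal ideals is a point $\xi\in\Lambda_r(t)$ lying over $\Gamma z^\circ$, with $L_\xi=L$. This proves part 2 and one inclusion in part 1.

By Lemma 3.3, there is only one such $\xi$. Thus $e\mathcal N_L$ is a finitely generated module over the completed local ring $\hat{\mathcal O}$ of $\Lambda_r(t)$ at $\xi$.

**Step 3: multiplicity one.** The module $e\mathcal N_L$ is nonzero by (4.5), and it is free over $R$. So it has depth $n$. By Proposition 3.5, $\hat{\mathcal O}$ is regular of dimension $n$. The Auslander–Buchsbaum formula shows that $e\mathcal N_L$ is free over $\hat{\mathcal O}$.

Its rank is one. Indeed, over an algebraic closure of $\mathrm{Frac}(R)$, the module $e\mathcal N$ becomes $E_r$ with generic $z$. There $\mathbf Z$ has simple spectrum, by Lemma 2.1.

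By Lemma 3.3, the maximal ideal of $\hat{\mathcal O}$ is generated by the maximal ideal of $R$ and the functions $\ell_k(x_0;\cdot)-\ell_k(x_0;\xi)$. Consider the largest quotient of $(E_r)_L$ on which the Gaudin operators are scalar. By (4.5), it is $\mathcal P_\xi/\mathfrak m\mathcal P_\xi$.

Lemma 4.3 and (4.3) now show that the corresponding quotient of $E(X)_L$ is one-dimensional. So each $E(X)_L$ is cyclic, and hence so is $E(X)$.

By Lemma 2.1, $(E_r)_L$ is self-dual as a module over the Gaudin operators. Its eigenspace therefore has dimension $\dim S$. By (4.3), the eigenspace in $E(X)$ is a line. This proves part 3.

**Step 4: every point occurs.** Suppose that $\Lambda_r(t)\ne\emptyset$, so that $E_r\ne0$. The points provided by Proposition 4.2 form a constructible subset of $\Lambda_r(t)$ of dimension $n$. By irreducibility, this subset is dense, also in the classical topology.

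Given $\xi\in\Lambda_r(t)$, choose a sequence of such points converging to it. After passing to a subsequence, the positions $z$ converge, and so do eigenvectors of norm one. Hence $L_\xi$ is an eigenvalue on $E_r$ at the limiting positions. Decompose the tensor word at each position into simple objects. By (G1), $L_\xi$ is an eigenvalue on some $E(X)$. ∎

# Part II. Ideals of Matrices of Complex Size

## 5. Feigin's Algebra and Its Two Localizations

Let $\mathcal K\subset\Psi$ be the skew field of fractions of $D$. Let $A=\mathbb C[x,\partial]$ be the Weyl algebra, and put $B=A[\partial^{-1}]=A'[\partial^{-1}]$.

The action of $\mathfrak{sl}_2$ on densities of weight $(1+t)/2$ identifies $U=U_t$ with the subalgebra of $A$ generated by
$$\partial,\qquad\theta+\tfrac{1+t}2,\qquad f=x^2\partial+(1+t)x=\theta(\theta+t)\partial^{-1}.$$
The same three elements are obtained by applying $a\mapsto a'$ to the generators for weight $(1-t)/2$.

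Thus $D$ and $D'$ are the generic fibers of the two Beilinson–Bernstein localizations of $U$. The action of $\mathrm{PGL}_2$ on $\mathcal K=\mathrm{Frac}(U)$ preserves both, and acts on each by changes of coordinate. The anti-involution $*$ exchanges $D$ and $D'$, and equals $-1$ on $\mathfrak{sl}_2$.

**Lemma 5.1.** $D\cap D'=A\cap A'=U$.

*Proof.* The algebras $A$, $A'$ and $U$ are graded subalgebras of $B=\bigoplus_k\mathbb C[\theta]\partial^k$. They agree for $k\ge0$. For $k>0$, their coefficients of $\partial^{-k}$ form the ideals generated by
$$[\theta]_k,\qquad[\theta+t]_k,\qquad[\theta]_k[\theta+t]_k,$$
respectively. The first two polynomials are coprime, so $A\cap A'=U$.

Now suppose that $P=Q'$ with $P,Q\in D$. We show that $P$ and $Q$ are regular at any finite point, which we translate to $0$. Give $x^i\partial^j$ the weight $i-j$. The prime preserves weights, and components of nonnegative weight are regular.

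In weight $-m<0$, let the components of $P$ and $Q$ be $a(\theta)x^{-m}$ and $b(\theta)x^{-m}$. Then
$$\frac{a(\theta)}{(\theta+1)\cdots(\theta+m)}=\frac{b(\theta+t)}{(\theta+t+1)\cdots(\theta+t+m)}.$$
The denominators are coprime, so both sides are polynomials. Both components therefore lie in $\mathbb C[\theta]\partial^m$. Hence $P,Q\in A$. ∎

For $t\notin\mathbb Z$, the Noetherian domain $U$ is hereditary [St]. So its projective modules of rank one are, up to isomorphism, the nonzero finitely generated right submodules $M\subset\mathcal K$. Homomorphisms between them are left multiplications.

Since $D$ is Euclidean, we can write $MD=m_+D$ and $MD'=m_-D'$. Flatness of $M$ and Lemma 5.1 give
$$M=m_+D\cap m_-D'.\tag{5.1}$$
Directly from the definition, we also have
$$M(g\partial^t)=D\cap gD'.\tag{5.2}$$

**Lemma 5.2.** *The module $M$ is stably free if and only if $m_+^{-1}m_-$ has order zero.*

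*Proof.* Given a finitely generated projective $U$-module, choose bases of its extensions to $D$ and to $D'$. Define its degree as the order of the Dieudonné determinant of the transition matrix over $\mathcal K$. This is independent of the bases, because $D$ is Euclidean and its units have order zero. We obtain a homomorphism
$$(\mathrm{rank},\deg):K_0(U)\to\mathbb Z^2.$$

Since $\theta+1=\partial x=\partial x'-t$, the ideal $(\theta+1)U+\partial U$ has $m_+=\partial$ and $m_-=1$. So the homomorphism is surjective. As $K_0(U)\cong K_0(\mathbb P^1)\cong\mathbb Z^2$ [H], it is an isomorphism. ∎

## 6. Gluing Ideals of the Weyl Algebra

### 6.1. Ideals of the Weyl Algebra

A point $\xi\in\mathcal C_r$ defines a complex of right modules $A^r\to A^{2r+1}\to A^r$, with maps
$$c\mapsto(\beta c,\alpha c,vc),\qquad(b,\tilde b,a)\mapsto\alpha b-\beta\tilde b+ua.$$
We use the Berest–Wilson theorem in the monad form of [BGK]: *taking middle cohomology is a bijection from $\bigsqcup_r\mathcal C_r$ onto the isomorphism classes of nonzero right ideals of $A$.*

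The map $(b,\tilde b,a)\mapsto a-v\beta^{-1}b$ is nonzero on this torsion-free module of rank one. It therefore identifies the cohomology with
$$J_\xi=\{a-v\beta^{-1}b:\ a\in A,\ b\in A^r,\ \alpha b+ua\in\beta A^r\}\subset\mathbb C(\partial)[x].$$
If $\alpha b+ua=\beta\tilde b$, then $K_\xi(a-v\beta^{-1}b)=a-v\alpha^{-1}\tilde b$.

Put $q=\det(\partial-Y)$. Using the adjugates of $\beta$ and $\alpha$, we find that $q\in J_\xi$ and $\det(x-Z)\in K_\xi J_\xi$. Hence
$$qA\subset J_\xi\subset q^{-1}A,\qquad J_\xi D=K_\xi^{-1}D.\tag{6.1}$$

Call a right $A$-submodule $J\subset\mathcal K$ *regular* if $\varphi A\subset J\subset\varphi^{-1}A$ for some $\varphi\in\mathbb C[\partial]$ with $\varphi(0)\ne0$. We use the same term for $A'$-modules.

**Lemma 6.1.** *Two regular modules $J,\tilde J$ with $JB=\tilde JB$ are equal.*

*Proof.* Choose one $\varphi$ that works for both, and let $P\in J$. Since $JB=\tilde JB$, we have $P\partial^k\in\tilde J$ for large $k$. Since $\operatorname{ad}\varphi$ is locally nilpotent on $A$, we also have $P\varphi^k\in\varphi A\subset\tilde J$ for large $k$. The polynomials $\partial^k$ and $\varphi^k$ are coprime, so $P\in\tilde J$. The reverse inclusion follows by symmetry. ∎

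### 6.2. The Module of a Calogero–Moser Oper

**Proposition 6.2.** *For $\xi\in\mathcal C_r^\times$, put $M_\xi=J_\xi\cap J'_{\iota_t\xi}$. Then $M_\xi$ is a stably free $U$-module of rank one, and*
$$M_\xi A=J_\xi,\qquad M_\xi A'=J'_{\iota_t\xi},\qquad M(L_\xi)=K_\xi M_\xi.$$
*If $L_\xi=g\partial^t$, then $M(L_\xi)D=D$ and $M(L_\xi)D'=gD'$. Distinct points of $\bigsqcup_r\mathcal C_r^\times$ give nonisomorphic modules.*

*Proof.* As $B$ is flat over $A$, the module $J_\xi B$ is given by the formula for $J_\xi$, with $B$ in place of $A$. That formula depends on $\alpha$ only modulo $\beta\,\mathrm{Mat}_r(B)$. So (3.2) gives
$$J_\xi B=J'_{\iota_t\xi}B.\tag{6.2}$$

By (6.1) and Lemma 5.1, $qU\subset M_\xi\subset q^{-1}U$. Thus $M_\xi$ is projective of rank one.

By (6.2), every element of $J_\xi$ lands in $M_\xi$ after right multiplication by a power of $\partial$. Hence $M_\xi B=J_\xi B$. The modules $M_\xi A$ and $M_\xi A'$ are regular, so Lemma 6.1 identifies them with $J_\xi$ and $J'_{\iota_t\xi}$.

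By (6.1), we may take $m_+=K_\xi^{-1}$ and $m_-=(K'_{\iota_t\xi})^{-1}$. Then $m_+^{-1}m_-=g$. Lemma 5.2 shows that $M_\xi$ is stably free, and (5.1) and (5.2) give the claims about $M(L_\xi)$.

Finally, $M_\xi\otimes_UA\cong J_\xi$ determines $\xi$. ∎

### 6.3. Completeness

Embed $\mathcal K$ in the skew field $\mathbb C(\theta)((\partial))$ of Laurent series in *increasing* powers of $\partial$. The *initial term* of an element is its lowest nonzero term. Initial terms are multiplicative. The initial term of $a(x)\in\mathbb C(x)^\times$ is its leading monomial at infinity, a multiple of some $x^i=[\theta]_i\partial^{-i}$.

**Lemma 6.3.** *For $\xi\in\mathcal C_r$, the initial term of $K_\xi$ is a function $\kappa_\xi(\theta)$ with integer zeros and poles, and $\kappa_\xi(\infty)=1$. If $\kappa_\xi=1$, then $Y$ is invertible.*

*Proof.* Let $\pi$ be the spectral projector onto the generalized kernel of $Y$. We have $\alpha^{-1}=\sum_kZ^kx^{-k-1}$. The part of $\beta^{-1}$ with negative powers of $\partial$ is the finite sum $\sum_kY^k\pi\,\partial^{-k-1}$. So the coefficient of $\partial^0$ in $K_\xi$ is
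$$\kappa_\xi=1-\sum_{k\ge0}\frac{vZ^kY^k\pi u}{(\theta+1)\cdots(\theta+k+1)}.$$

Similarly, by (3.1), the coefficient of $\partial^0$ in $K_\xi^{-1}$ is nonzero and has only integer poles. Thus $K_\xi$ and $K_\xi^{-1}$ both have valuation at most zero, and so both have valuation zero. The two coefficients are therefore the initial terms, and they are inverse to each other. This proves the first claim.

The coefficient of $-\theta^{-1}$ in the expansion of $\kappa_\xi$ at infinity is
$$v\pi u=\operatorname{tr}\bigl(\pi(1+[Y,Z])\bigr)=\operatorname{rank}\pi.$$
This proves the second claim. ∎

**Theorem 6.4.** *Let $M\subset\mathcal K$ be a stably free $U$-module of rank one. For generic $\gamma\in\mathrm{PGL}_2$, there is $\xi\in\bigsqcup_r\mathcal C_r^\times$ with $\gamma(M)\cong M_\xi$.*

*Proof.* Write a nonzero element of $M$ as $m_+P=m_-Q$, with $P\in D$ and $Q\in D'$. Then $m_+^{-1}m_-=PQ^{-1}$. By Lemma 5.2, $P$ and $Q$ have the same order $d$.

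Both are differential operators on $\mathbb P^1$. Away from finitely many points, they are regular and have invertible symbol. Replace $M$ by $\gamma(M)$, with $\gamma$ chosen so that $\infty$ is not one of the exceptional points.

The vector field underlying $f$ does not vanish at $\infty$. Hence
$$P=\sum_{j\le d}a_j(x)f^j,\qquad Q=\sum_{j\le d}b_j(x')f^j,$$
where all $a_j,b_j$ are regular at $\infty$, and $a_d,b_d$ are nonzero there. Both initial terms are constant multiples of $f^d$. Thus the initial term of $m_+^{-1}m_-$ is a constant.

Left multiplication of $M$ by an element of $\mathcal K^\times$ does not change $m_+^{-1}m_-$. By the Berest–Wilson theorem, we may therefore assume that
$$MA=J_\xi,\qquad MA'=c\,J'_\eta,$$
for Calogero–Moser points $\xi,\eta$ and some $c\in\mathcal K^\times$. Extending both equalities to $\mathbb C(\partial)[x]$ shows that $c$ is a unit of that ring. So $c\in\mathbb C(\partial)^\times$.

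The units of $D$ are the nonzero rational functions. Hence (6.1) gives
$$K_\xi\,c\,(K'_\eta)^{-1}=a(x)\,m_+^{-1}m_-\,b(x')$$
for some nonzero rational functions $a,b$.

Let $i,j$ be the degrees of $a,b$ at infinity, and let $k$ be the order of vanishing of $c$ at $\partial=0$. Comparing initial terms,
$$\frac{\kappa_\xi(\theta)}{\kappa_\eta(\theta+t+k)}\,\partial^k=\mathrm{const}\cdot[\theta]_i\,[\theta+t-i]_j\,\partial^{-i-j}.$$

Now separate the zeros and poles in $\mathbb Z$ from those in $\mathbb Z-t$. The first set shows that $\kappa_\xi$ is proportional to $[\theta]_i$. Since $\kappa_\xi(\infty)=1$, we get $i=0$ and $\kappa_\xi=1$. In the same way, the second set gives $j=0$ and $\kappa_\eta=1$. Then $k=0$ as well.

By Lemma 6.3, both $\xi$ and $\eta$ have invertible $Y$. Also $c$ has no zero or pole at $0$. So $cJ_\eta'$ and $J'_{\iota_t\xi}$ are regular. By (6.2), both generate $MB$ over $B$, and Lemma 6.1 shows that they are equal.

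Finally, flatness and Lemma 5.1 give $M=MA\cap MA'=M_\xi$. ∎

# Part III. The Correspondence in Complex Rank

## 7. Proof of the Main Theorem

### 7.1. Type $A$

By (5.2), $M(\gamma L)=\gamma(M(L))$ for $\gamma\in\mathrm{PGL}_2$. The module $\gamma(M)$ is a twist of $M$ by an automorphism of $U$. This operation preserves stable freeness.

By (G4), any two eigenlines can be moved by a single $\gamma$ so that both markings are finite. By Theorem 4.4, their opers are then $L_\xi$ and $L_\eta$ for some $\xi,\eta$.

By Proposition 6.2, the associated modules are stably free of rank one. If they are isomorphic, then $\xi=\eta$, so the opers agree. Then the markings agree by (G3), and the lines agree by Theorem 4.4(3). Thus the map in Theorem 1.1(1) is well defined and injective.

Conversely, let $M$ be stably free of rank one. By Theorem 6.4 and Proposition 6.2, $M\cong M(\gamma^{-1}L_\xi)$ for some $\gamma$ and $\xi$. By Theorem 4.4 and (G4), $\gamma^{-1}L_\xi$ is the oper of an eigenline. This proves part 1.

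### 7.2. Type $B$

The dual of $M\subset\mathcal K$ is $M^\vee=\{a\in\mathcal K:a^*M\subset U\}$. Duality of projective modules commutes with extension of scalars, and $*$ exchanges $D$ and $D'$. Hence
$$M^\vee D=(m_-^*)^{-1}D,\qquad M^\vee D'=(m_+^*)^{-1}D'.$$

For $M=M(L_\xi)$, take $m_+=1$ and $m_-=g$. Then (5.1) and Lemma 3.2 give
$$M(L_\xi)^\vee\cong D\cap g^*D'=M(L_{\tau\iota_t\xi}).$$
By Proposition 6.2, $M(L_\xi)$ is self-dual exactly when $\iota_t\xi=\tau\xi$. This is the equation defining $\Lambda_r(t)$ in Type $B$.

Duality commutes with $\mathrm{PGL}_2$. So the argument of Section 7.1, applied with the Type $B$ case of Theorem 4.4, proves part 2.

### 7.3. Morphisms

Let $L=g\partial^t$ and $\tilde L=\tilde g\partial^t$ be opers of eigenlines. By Proposition 6.2 and equivariance, $M(L)D=D$ and $M(L)D'=gD'$.

So an element $P\in\mathcal K$ maps $M(L)$ into $D\cap\tilde gD'$ exactly when $P\in D$ and $Pg\in\tilde gD'$. The last condition says that $PL\in\tilde LD$. This proves part 3, and completes the proof of Theorem 1.1. ∎

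## 8. Applications

**Corollary 8.1 (Type $C$ and Transfer Between Types).** *For $t\notin\mathbb Z$, the following sets of opers coincide:*

1. *the opers of Gaudin eigenlines for $\mathrm O_{t+1}$;*
2. *the opers of Gaudin eigenlines for $\mathrm{Sp}_{t-1}$;*
3. *the opers $L$ of Gaudin eigenlines for $\mathrm{GL}_t$ that satisfy $L^*=L$.*

*Moreover, Theorem 1.1(2) holds with $\mathrm{Sp}_{t-1}$ in place of $\mathrm O_{t+1}$.*

*Proof.* By equivariance, it suffices to treat finite markings. The first and third sets agree by Theorem 4.4, Lemma 3.2 and the injectivity of $\xi\mapsto L_\xi$.

The parity theorem of [Ri] identifies the center for $\mathrm{Sp}_{t-1}$ with the center for $\mathrm O_{1-t}$, and inverts the universal oper. So the two Gaudin models have the same eigenlines, with mutually inverse opers.

For $\xi\in\Lambda_r(-t)$ in Type $B$, the inverse of $K_\xi\partial^{-t}K_{\tau\xi}^{-1}$ is $K_{\tau\xi}\partial^tK_\xi^{-1}$. Since $\tau$ maps $\Lambda_r(-t)$ bijectively onto $\Lambda_r(t)$, the first two sets agree. The last assertion follows from Theorem 4.4(3) for $\mathrm O_{1-t}$. ∎

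The correspondence also gives symmetries of the spectrum that are not visible in its definition.

**Corollary 8.2.** *The $\mathrm{PGL}_2$-action on the Gaudin eigenlines of $\mathrm{GL}_t$ extends to an action of $\mathrm{Aut}(U_t)$. For a polynomial $\varphi$, the automorphism $x\mapsto x-\varphi(\partial)$, $\partial\mapsto\partial$ acts on eigenlines with finite markings by*
$$(Z,Y)\mapsto(Z+\varphi(Y),Y).$$
*Thus it moves the marked points by a Calogero–Moser flow.*

*Proof.* The first claim follows from Theorem 1.1. The stated automorphism of $\mathcal K$ preserves $A$ and commutes with the prime, so it preserves $U=A\cap A'$.

Modulo $\beta\,\mathrm{Mat}_r(A)$, it sends $x-Z$ to $x-Z-\varphi(Y)$. It therefore carries $J_\xi$ and $M_\xi$ to the corresponding modules for $(Z+\varphi(Y),Y,u,v)$. By Theorem 4.4(2), the marked points are the eigenvalues of $Z$ and $W$. ∎
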